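\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\title{Testing Identity in Exponential Families\\ with Sublinearly Many Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider identity testing in an arbitrary exponential family. We are given an explicit distribution $p$ and samples from a distribution $q$ for which $\log(q/p)$ lies in a known $N$-dimensional space of functions, and must decide whether $q=p$ or $\|q-p\|_1\ge\eps$. We show that $\tO(N^{3/4}/\eps+\sqrt N/\eps^2)$ samples suffice, where the hidden factor is polylogarithmic in $N$, $1/\eps$ and the size of the parameters. No regularity of $p$ is assumed. In particular, Ising models on $n$ spins, with arbitrary graphs, signs and fields, can be tested with $\tO(n^{3/2}/\eps+n/\eps^2)$ samples even at low temperature, whereas learning them takes $\Theta(n^2/\eps^2)$. The general bound is optimal up to logarithmic factors when $\eps\le N^{-1/4}$. We also show that no polynomial saving is possible if one only knows that $q-p$ has the sign of a function in an $N$-dimensional space.
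\end{abstract}

\section{Introduction}\label{sec:intro}

Is it cheaper to check a statistical model than to fit one? For distributions on $N$ points the answer is known precisely. Learning an unknown distribution $q$ to $L_1$ error $\eps$ takes $\Theta(N/\eps^2)$ samples. \emph{Identity testing}, which is the task of deciding whether $q$ equals an explicit $p$ or is $\eps$-far from it, takes only $\Theta(\sqrt N/\eps^2)$~\cite{Pan08,VV14}. Diakonikolas, Kane and Nikishkin~\cite{DKN15a} showed that this saving persists for structured distributions on the line. If $q-p$ changes sign essentially $k$ times, then $O(\sqrt k/\eps^2)$ samples are enough, whatever the size of the domain. One algorithm thereby handles most univariate shape restrictions.

In high dimensions there is no order along which to count sign changes. Structure is instead most often expressed by an \emph{exponential family}, in which the log-density is a linear combination of $N$ known statistics. Ising and Potts models, Markov random fields, log-linear models and Gaussians are all of this form. Every such family can be learned from $O(N/\eps^2)$ samples. For testing, the classical score test suggests the rate $\sqrt N/\eps^2$, but its analysis needs the linear combinations of the statistics to have light tails under $p$. This can fail badly for strongly interacting models. To our knowledge, even for Ising models on $n$ spins with weights in $[-1,1]$ and constant $\eps$, no tester using $o(n^2)$ samples was known. We therefore ask: \emph{is identity testing easier than learning in every exponential family?}

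We show that it is, as long as the parameters are not exponentially large. Informally, our main result (Theorem~\ref{thm:main}) is the following. \emph{In every exponential family with $N$ parameters of quasi-polynomial size, and for every null hypothesis, identity can be tested with $\tO(N^{3/4}/\eps+\sqrt N/\eps^2)$ samples.} We need no high-temperature condition, no correlation inequality, no hypercontractivity and no lower bound on the Fisher information. Table~\ref{tab:results} lists some consequences. The theorem concerns sample complexity only. A polynomial-time tester of this generality is ruled out by known hardness results, which we recall below.

\begin{table}[t]
\centering
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Class of distributions} & \textbf{This paper} & \textbf{Via learning}~\cite{DL01,DMR20}\\
\hline\hline
$N$-parameter exponential family & $\tO(N^{3/4}/\eps+\sqrt N/\eps^2)$ & $O(N/\eps^2)$\\ \hline
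Ising models on $n$ spins, unknown graph & $\tO(n^{3/2}/\eps+n/\eps^2)$ & $O(n^2/\eps^2)$\\ \hline
Ising models, known graph with $k\ge n$ edges & $\tO(k^{3/4}/\eps+\sqrt k/\eps^2)$ & $O(k/\eps^2)$\\ \hline
Pairwise Markov random fields on $[a]^n$ & $\tO((an)^{3/2}/\eps+an/\eps^2)$ & $O((an)^2/\eps^2)$\\ \hline
Order-$r$ Markov random fields on $\{\pm1\}^n$ & $\tO(n^{3r/4}/\eps+n^{r/2}/\eps^2)$ & $O(n^r/\eps^2)$\\ \hline
Gaussians truncated to a known set in $\R^d$ & $\tO(d^{3/2}/\eps+d/\eps^2)$ & $O(d^2/\eps^2)$\\ \hline
\end{tabular}
\caption{Sample bounds for identity testing in $L_1$ distance. The notation $\tO$ hides the factor $\log^3(NR/\eps)$, where $N$ is the number of parameters and $R$ bounds $\|\log(q/p)\|_{L_2(p)}$. The last column is the best earlier bound we know of that applies to the whole class.}
\label{tab:results}
\end{table}

The condition of~\cite{DKN15a} has a more literal generalization. A function on the line has at most $k$ sign changes exactly when it has the sign of a polynomial of degree at most $k$. One could therefore assume only that $q-p$ has the \emph{sign} of a function in a known $N$-dimensional space. We prove that this assumption gives no polynomial saving over $N/\eps^2$ (Theorem~\ref{thm:sign}). The same construction shows that our main theorem fails for logistic regression, the simplest \emph{conditional} exponential family.

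\subsection{Related and Prior Work}

\noindent\textbf{Testing Structured Distributions.}
The univariate framework of~\cite{DKN15a} was extended to two unknown distributions in~\cite{DKN15b}, and to histograms and unions of rectangles in fixed dimension in~\cite{DKP19,DKL24}. Bun, Desai and Ferreira Pinto~\cite{BDF26} study testing with respect to a general class of distinguishing functions. In high dimensions, testers that beat learning are known for product distributions and for classes of Bayesian networks~\cite{CDKS17,DP17}. They rely on the factorization of the density.

\smallskip
\noindent\textbf{Testing and Learning Ising Models.}
Daskalakis, Dikkala and Kamath~\cite{DDK18} initiated the testing of Ising models. They work with the symmetrized KL divergence. For edge weights at most $\beta$ and fields at most $h$, their general tester gives an $L_1$ tester with $\tO((n^4\beta^2+n^2h^2)/\eps^4)$ samples. Better bounds hold for forests, for ferromagnets and at high temperature~\cite{DDK18,GLP18,BBCSV19}. Devroye, Mehrabian and Reddad~\cite{DMR20} showed that learning an Ising model in $L_1$ takes $\Theta(n^2/\eps^2)$ samples. Their upper bound is a VC-dimension argument~\cite{DL01} that applies to every exponential family. Bez\'akov\'a et al.~\cite{BBCSV19} showed that identity testing for low-temperature antiferromagnetic Ising models has no polynomial-time algorithm unless $\mathrm{RP}=\mathrm{NP}$.

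\smallskip
\noindent\textbf{Comparison with Prior Work.}
Earlier testers in this area typically show that a far alternative must visibly move some low-order moments. An example is the tester of De, Li, Nadimpalli and Servedio~\cite{DLNS24} for low-degree truncations of hypercontractive product distributions. We do not try to prove such a statement. We show instead that \emph{there are few alternatives that leave the moments nearly unchanged}, and we test for each of them.

Several ingredients are borrowed. The formula expressing the symmetrized KL divergence through the means of the sufficient statistics is classical, and is central to~\cite{DDK18}. There it is applied to the null and an alternative, while we apply it to two alternatives. Outlier removal comes from~\cite{BFKV98,DV04}. Our moment statistics are standard quadratic ones (cf.~\cite{CQ10}), and testing against a cover goes back to Le Cam and Birg\'e~\cite{Bir83}. From~\cite{DKN15a} we take the idea of working at several obliviously chosen scales, so that a discrepancy confined to a small set pays for a more expensive scale by being larger in $L_2$. The new ingredient is the entropy bound of Lemma~\ref{lem:structural}.

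\section{Our Results and Techniques}\label{sec:results}

\subsection{Basic Definitions}

Let $p$ be a probability distribution on a measurable space $X$. Let $V\subseteq L_2(p)$ be a subspace of dimension $N\ge2$, and let $R\ge2$. We define
\[
\cE(p,V,R)=\Big\{\text{probability distributions } q:\ \tfrac{dq}{dp}=e^{v}\text{ for some } v\in V \text{ with } \|v\|_{L_2(p)}\le R\Big\}.
\]
Fix an orthonormal basis $\phi=(\phi_1,\dots,\phi_N)$ of $V$. Each $q\in\cE(p,V,R)$ then has density $e^{\ip{\theta}{\phi}}$ for a unique $\theta\in\R^N$, and $|\theta|\le R$. Here $|\cdot|$ is the Euclidean norm. We write $\|\cdot\|_F$ and $\|\cdot\|_{\rm op}$ for the Frobenius and operator norms. Throughout, $0<\eps\le1$ and
\[
\Lambda=\log(NR/\eps).
\]
The $L_1$ distance is $\|q-p\|_1=\E_p|dq/dp-1|$. For $G\subseteq X$, the Hellinger distance restricted to $G$ is given by
\[
d_G(q,q')^2=\int_G\Big(\sqrt{dq/dp}-\sqrt{dq'/dp}\Big)^2dp .
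\]
An \emph{identity tester} for a class receives independent samples from $q$. It must output ``YES'' with probability at least $2/3$ if $q=p$, and ``NO'' with probability at least $2/3$ if $q$ belongs to the class and $\|q-p\|_1\ge\eps$.

\subsection{Our Results}

\begin{theorem}[Main]\label{thm:main}
For every $p,V,R$ and $\eps$ as above, there is an identity tester for $\cE(p,V,R)$ that uses
\[
O\left(\Big(\frac{N^{3/4}}{\eps}+\frac{\sqrt N}{\eps^2}\Big)\log^3\frac{NR}{\eps}\right)
\]
samples. The implied constant is universal.
\end{theorem}

To apply the theorem, consider densities proportional to $\exp(\sum_{i=1}^k\vartheta_iT_i)$ with respect to any finite base measure, where $|T_i|\le1$ and $|\vartheta_i|\le\beta$. Let $V$ be the span of $1,T_1,\dots,T_k$. For two members $p,q$ of the family, the exponents differ by at most $2\beta k$ everywhere, and hence so do the logarithms of the normalizing constants. Thus $\log(dq/dp)$ lies in $V$ and is bounded by $4\beta k$. Taking the $T_i$ to be the monomials of degree one and two on $\{\pm1\}^n$ gives the following.

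\begin{corollary}\label{cor:ising}
Let $\beta\ge1$. Identity testing for Ising models on $n\ge2$ spins, with all edge weights and external fields in $[-\beta,\beta]$, can be done with $O\big((n^{3/2}/\eps+n/\eps^2)\log^3(n\beta/\eps)\big)$ samples.
\end{corollary}

The other rows of Table~\ref{tab:results} follow by counting statistics. The second term of Theorem~\ref{thm:main} is necessary, by the construction of Paninski~\cite{Pan08}.

\begin{proposition}\label{prop:lb}
Let $\eps\le1/4$. For every $N$ there are $p$ and $V$ such that identity testing for $\cE(p,V,2)$ needs $\Omega(\sqrt N/\eps^2)$ samples. Identity testing for Ising models with $\beta=\mathrm{poly}(n/\eps)$ needs $\Omega(n/\eps^2)$ samples.
\end{proposition}

Hence, up to logarithmic factors, Theorem~\ref{thm:main} is optimal for $\eps\le N^{-1/4}$, and Corollary~\ref{cor:ising} is optimal for $\eps\le n^{-1/2}$. For larger $\eps$ we do not claim that the exponent $3/4$ is the right one.

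Our second theorem shows that the exponential form cannot be replaced by a condition on signs, even when the parameters have quasi-polynomial size.

\begin{theorem}\label{thm:sign}
For every $\eta>0$ there is a constant $C$ such that the following holds for all large $N$. There are a finite set $X$, a map $\phi:X\to[-1,1]^N$ and a finite set $\Theta\subset\R^N$, with $|\theta|\le\exp(\log^CN)$ and $|\ip{\theta}{\phi(x)}|\ge1$ for all $\theta\in\Theta$ and $x\in X$, that have the following property. Let $p$ be uniform on $X\times\{\pm1\}$. For every $\eps\in(0,1]$, distinguishing $p$ from the class of distributions
\[
q_\theta(x,y)=p(x,y)\big(1+\eps\, y\,\sign\ip{\theta}{\phi(x)}\big),\qquad\theta\in\Theta,
\]
all of which are at $L_1$ distance $\eps$ from $p$, requires at least $N^{1-\eta}/\eps^2$ samples.
\end{theorem}

At the end of Section~\ref{sec:lb} we deduce that testing the global null in logistic regression can require $N^{1-\eta}$ samples, even when the distribution of the covariates is known.

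\subsection{Our Techniques}

We outline the proof of Theorem~\ref{thm:main} for constant $\eps$, ignoring logarithms. The first step discards a small set of outliers and whitens the statistics.

\begin{lemma}[Outlier removal, after~\cite{BFKV98,DV04}]\label{lem:outlier}
Let $\delta,\gamma\in(0,1]$ and $L=N\log(1+1/\gamma)/\delta$. There is a set $G\subseteq X$ with $p(X\setminus G)\le\delta$ such that, for
\[
M=\E_p[\one_G\,\phi\phi^{\top}]+\gamma I\qquad\text{and}\qquad u=\one_G\,M^{-1/2}\phi,
\]
we have $|u(x)|^2\le L$ for all $x\in X$.
\end{lemma}

For a distribution $q$, put $\mu_q=\E_q[u]$ and $S_q=\E_q[uu^\top]$. Note that $S_p=I-\gamma M^{-1}\preceq I$. We call $q$ \emph{$s$-quiet} (with respect to $u$ and $L$) if
\[
|\mu_q-\mu_p|^2\le s\qquad\text{and}\qquad\|S_q-S_p\|_F^2\le Ls .
\]
Distributions that are not quiet are easy to detect.

\begin{lemma}[Moment tester]\label{lem:moment}
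Suppose that $0<s\le1$ and $Ls\le N$. There is a test using $O(\sqrt N/s)$ samples from an arbitrary distribution $q$ that, with probability at least $9/10$, outputs ``YES'' if $q=p$ and ``NO'' if $q$ is not $s$-quiet.
\end{lemma}

Both lemmas are proved in the appendix. With $m$ samples we can afford $s\approx\sqrt N/m$. The difficulty is that a quiet distribution need not be close to $p$. The function $\log(dq/dp)$ may be enormous and negative on a tiny set. Whitening is then governed by that set, and the behavior of $q$ elsewhere hardly affects the moments.

Our structural lemma says that the quiet members of the family are nevertheless few. They can be covered by about $\exp(Ls)$ small Hellinger balls. To see why, take two quiet members $q,q'$ and let $v=\log(dq'/dq)$. Since $v$ is linear in the statistics and both distributions have nearly the same means, $\E_{q'}v-\E_qv$ is small compared with the norm of $v$. But this difference equals $\E_q[v(e^v-1)]$, and the integrand is nonnegative, so there is no cancellation. Therefore, when $v$ has large norm, its $L_1(q)$ norm is much smaller than its $L_2(p)$ norm.

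This can happen for two reasons. First, $v$ may lie in a direction in which $q$ has much less variance than $p$. The bound on $S_q$ leaves only $O(Ls)$ such directions. Second, $v$ may be concentrated on a set of probability about $s$. A Gaussian width computation shows that such functions can be described with about $Ls$ bits. So about $Ls$ bits suffice to halve our uncertainty about the parameter, and $O(\log R)$ halvings determine $q$.

A class with a cover of size $\exp(Ls)$ can be tested with about $Ls\approx N^{3/2}/m$ samples, by a union bound. This is at most $m$ once $m\approx N^{3/4}$.

For small $\eps$, the choice $\delta\approx\eps$ would give a term $N^{3/4}/\eps^{3/2}$. We do better by trying all scales. If $q$ falls short of $p$ by a factor $1-\tau$ on a set of mass about $\eps/\tau$, then we may discard mass $\delta\approx\eps/\tau$. The entropy is proportional to $1/\delta$ and each sample supplies evidence $\tau^2\delta$. Their ratio is about $1/\eps^2$ at every scale.

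\section{Testing Identity in an Exponential Family}\label{sec:main}

Let $c=10^{-8}$, and let $K$ be a sufficiently large universal constant.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{
\textbf{Algorithm} Test-Identity$(p,V,R,\eps)$\\
Input: sample access to a distribution $q$.\\
Output: ``YES'' if $q=p$; ``NO'' if $q\in\cE(p,V,R)$ and $\|q-p\|_1\ge\eps$.
\begin{enumerate}
\item Set $j_0=\lceil\log_2(4/\eps)\rceil$, \ $m=\big\lceil Kj_0\big(N^{3/4}\Lambda^{3/2}/\eps+\sqrt N\Lambda/\eps^2\big)\big\rceil$ \ and \ $s=\sqrt N/m$.
\item For $j=1,\dots,j_0$, do the following without drawing samples.
\begin{enumerate}
\item Set $\tau_j=2^{-j}$, \ $\delta_j=\eps/(8j_0\tau_j)$, \ $\rho_j=\tau_j\sqrt{\delta_j}$ \ and \ $\gamma_j=c\rho_j^2/R^2$. Obtain $G_j,u_j,L_j$ from Lemma~\ref{lem:outlier} with parameters $\delta_j,\gamma_j$.
\item Let $\cQ_j$ be the set of members of $\cE(p,V,R)$ that are $s$-quiet with respect to $u_j$ and $L_j$. Partition $\cQ_j$ into as few classes as possible, each of $d_{G_j}$-diameter at most $\rho_j/4$.
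\item Put $A_j(q')=\{x\in G_j:\frac{dq'}{dp}(x)\le1-\tau_j\}$, and call $q'$ \emph{$j$-deficient} if $p(A_j(q'))\ge\delta_j$. From each class that has a $j$-deficient member, choose one such member $q'$ and add $A_j(q')$ to a list $\cF_j$.
\end{enumerate}
\item Draw $O(m\log j_0)$ samples. For each $j$, use them to run the tester of Lemma~\ref{lem:moment} with $u_j,L_j,s$, amplified by majority vote to error probability $1/(20j_0)$.
\item Draw $m$ more samples, and let $\widehat q$ be their empirical distribution. Output ``NO'' if some test in Step~3 did, or if $\widehat q(A)\le(1-\tau_j/8)\,p(A)$ for some $j$ and some $A\in\cF_j$. Otherwise output ``YES''.
\end{enumerate}
}}
\medskip

\begin{proposition}\label{prop:alg}
Test-Identity is an identity tester for $\cE(p,V,R)$, and it draws $O(\Lambda^3(N^{3/4}/\eps+\sqrt N/\eps^2))$ samples.
\end{proposition}

This proves Theorem~\ref{thm:main}. The analysis rests on the following bound for the number of classes in Step~2(b), which we prove in Sections~\ref{sec:one} and~\ref{sec:all}.

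\begin{lemma}[Structural Lemma]\label{lem:structural}
Let $\rho,\delta\in(0,1]$, $\gamma=c\rho^2/R^2$ and $0<s\le c\rho^2$. Let $G,u,L$ be given by Lemma~\ref{lem:outlier}. Then the set $\cQ$ of $s$-quiet members of $\cE(p,V,R)$ can be partitioned into
\[
\exp\Big(O\big((1+Ls\log L)\cdot\log(R/\rho)\big)\Big)
\]
classes, each of $d_G$-diameter at most $\rho/4$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
The sample bound follows from $j_0=O(\Lambda)$ and $\log j_0=O(\sqrt\Lambda)$.

We next check the hypotheses of the lemmas. Since $\eps/8\le\tau_j\le1/2$, we have
\[
\frac{\eps}{4j_0}\le\delta_j\le1\qquad\text{and}\qquad\frac{\eps^2}{64j_0}\le\rho_j^2\le1 .
\]
It follows that $\log(1+1/\gamma_j)$, $\log(R/\rho_j)$ and $\log L_j$ are all $O(\Lambda)$. Also $s\le\eps^2/(Kj_0\Lambda)$. For large $K$ this gives $s\le c\rho_j^2$ and $L_js=O(N\Lambda s/\delta_j)\le N$. So Lemmas~\ref{lem:moment} and~\ref{lem:structural} apply at every level $j$. We also record that
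\begin{equation}\label{eq:evidence}
m\rho_j^2\ge K\Lambda/64 .
\end{equation}

\emph{Completeness.} Let $q=p$. By Lemma~\ref{lem:structural}, $|\cF_j|\le\exp(O(\Lambda+\Lambda^2L_js))$. Since $\delta_j\rho_j^2=(\eps/8j_0)^2$,
\[
\frac{\Lambda^2L_js}{m\rho_j^2}=O\Big(\frac{N^{3/2}\Lambda^3}{m^2\delta_j\rho_j^2}\Big)=O\Big(\frac{N^{3/2}\Lambda^3j_0^2}{m^2\eps^2}\Big)=O(K^{-2}).
\]
Together with \eqref{eq:evidence}, this shows that $|\cF_j|\le\exp(m\rho_j^2/256)$ for large $K$. Each $A\in\cF_j$ has $p(A)\ge\delta_j$, so the multiplicative Chernoff bound gives
\[
\Pr\big[\widehat q(A)\le(1-\tau_j/8)p(A)\big]\le\exp(-m\tau_j^2\delta_j/128)=\exp(-m\rho_j^2/128).
\]
Thus the list $\cF_j$ causes a rejection with probability at most $\exp(-m\rho_j^2/256)$, which is at most $1/(20j_0)$ by \eqref{eq:evidence}. Summing over $j$ and adding the errors of Step~3, the algorithm outputs ``NO'' with probability at most $1/10$.

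\emph{Soundness.} Let $q\in\cE(p,V,R)$ satisfy $\|q-p\|_1\ge\eps$, and put $f=\max(0,1-dq/dp)$. Then $0\le f\le1$ and $\E_pf\ge\eps/2$. Pointwise, $f\le\tau_{j_0}+\sum_{j=1}^{j_0}\tau_j\one[f\ge\tau_j]$, and $\tau_{j_0}\le\eps/4$. Hence there is a level $j$ with
\[
p(f\ge\tau_j)\ge\frac{\eps}{4j_0\tau_j}=2\delta_j .
\]
Since $p(X\setminus G_j)\le\delta_j$, the distribution $q$ is $j$-deficient.

If $q\notin\cQ_j$, then Step~3 rejects with probability at least $19/20$. Otherwise the class of $q$ has a $j$-deficient member. So $\cF_j$ contains a set $A=A_j(q')\subseteq G_j$ with $p(A)\ge\delta_j$ and $d_{G_j}(q,q')\le\rho_j/4$. By the triangle inequality in $L_2(A,p)$,
\[
\sqrt{q(A)}\le\sqrt{q'(A)}+\frac{\rho_j}4\le\Big(\sqrt{1-\tau_j}+\frac{\tau_j}4\Big)\sqrt{p(A)}\le\Big(1-\frac{\tau_j}4\Big)\sqrt{p(A)} .
\]
Therefore $q(A)\le(1-\tau_j/4)p(A)$. By Chebyshev's inequality and \eqref{eq:evidence},
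\[
\Pr\big[\widehat q(A)>(1-\tau_j/8)p(A)\big]\le\frac{p(A)/m}{(\tau_jp(A)/8)^2}\le\frac{64}{m\rho_j^2}\le\frac1{10}.
\]
So Step~4 rejects with probability at least $9/10$.
\end{proof}

\subsection{Proof of the Structural Lemma: One Scale}\label{sec:one}

We work under the hypotheses of Lemma~\ref{lem:structural}. Note that $L\ge2$. For $q\in\cQ$ with parameter $\theta$, let $\xi_q=M^{1/2}\theta$. Then $\ip{\xi_q}{u}=\one_G\log(dq/dp)$.

Let $q,q'\in\cQ$ and $v=\log(dq'/dq)$. Both $\mu_q$ and $\mu_{q'}$ are within $\sqrt s$ of $\mu_p$, so
\begin{equation}\label{eq:key}
\E_q\big[\one_G\,v\,(e^v-1)\big]=\E_{q'}[\one_Gv]-\E_q[\one_Gv]=\ip{\xi_{q'}-\xi_q}{\mu_{q'}-\mu_q}\le2\sqrt s\,|\xi_{q'}-\xi_q| .
\end{equation}
Define the \emph{spread} of a set $T\subseteq\cQ$ to be the Euclidean diameter of $\{\xi_q:q\in T\}$.

\begin{lemma}\label{lem:halve}
Let $\lambda\ge\rho$. Every $T\subseteq\cQ$ of spread at most $\lambda$ can be partitioned into $\exp(O(1+Ls\log L))$ sets of spread at most $\lambda/2$.
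\end{lemma}

We use two standard facts~\cite[Sections 4.2 and 7.4]{Ver18}. First, the unit ball of $\R^k$ can be covered by $(1+2/r)^k$ balls of radius $r$. Second, by Sudakov's inequality, a bounded set $W\subset\R^N$ can be covered by $\exp(O(w^2/r^2))$ balls of radius $r$, where $w=\E\sup_{a\in W}\ip{\zeta}{a}$ and $\zeta$ is a standard Gaussian vector.

\begin{proof}
Fix one $q\in T$. For $q'\in T$ let $z=(\xi_{q'}-\xi_q)/\lambda$, so that $|z|\le1$. We will write $z$ as a sum of three vectors. One of them is short, and the other two lie in sets that depend only on $q$ and have small covers.

\emph{Splitting the log-likelihood ratio.} Let $g=\ip zu$. Then $\lambda g=\one_G\log(dq'/dq)$ and $|g|\le\sqrt L$. Write $g=g_1+g_2$, where $g_1=g\cdot\one[\lambda|g|\le1]$. For every real $t$ we have $t(e^t-1)\ge\frac12\min(t^2,|t|)$. Hence \eqref{eq:key} gives $\lambda^2\,\E_qg_1^2+\lambda\,\E_q|g_2|\le4\lambda\sqrt s$. Since $\sqrt s\le\sqrt c\,\lambda$, we obtain
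\begin{equation}\label{eq:split}
\E_qg_1^2\le4\sqrt c\qquad\text{and}\qquad\E_q|g_2|\le4\sqrt s .
\end{equation}

\emph{The decomposition.} Let $\Gamma=\gamma M^{-1}$ and
\[
H=S_q+\Gamma=I+(S_q-S_p).
\]
As $\|S_q-S_p\|_F^2\le Ls$, at most $4Ls$ eigenvalues of $H$ are smaller than $1/2$. Let $\Pi$ be the orthogonal projection onto the span of the corresponding eigenvectors. Let $J$ act as $H^{-1}$ on the kernel of $\Pi$ and as zero on its range. Then $JH=I-\Pi$, $JHJ=J$ and $0\preceq J\preceq2I$. Since $Hz=\E_q[gu]+\Gamma z$,
\begin{equation}\label{eq:decomp}
z=\Pi z+J\big(\E_q[g_1u]+\Gamma z\big)+J\,\E_q[g_2u].
\end{equation}

\emph{The first term} lies in the unit ball of a fixed subspace of dimension at most $4Ls$. This ball can be covered by $41^{4Ls}$ balls of radius $1/20$.

\emph{The second term} is short. If $\theta,\theta'$ are the parameters of $q,q'$, then
\[
z^\top\Gamma z=\gamma|\theta'-\theta|^2/\lambda^2\le4\gamma R^2/\rho^2=4c .
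\]
Let $e$ be a unit vector and $a=Je$. Then $a^\top Ha=e^\top Je\le2$. By Cauchy--Schwarz and \eqref{eq:split},
\[
\E_q[g_1\ip au]+a^\top\Gamma z\le\big(\E_qg_1^2+z^\top\Gamma z\big)^{1/2}\big(a^\top S_qa+a^\top\Gamma a\big)^{1/2}\le\sqrt{2(4\sqrt c+4c)}\le\frac1{20}.
\]
The left side is the inner product of $e$ with the second term of \eqref{eq:decomp}. That term therefore has norm at most $1/20$.

\emph{The third term} lies in $JW$, where
\[
W=\big\{\E_q[fu]:\ f:X\to[-\sqrt L,\sqrt L],\ \ \E_q|f|\le4\sqrt s\big\}.
\]
Let $t=\sqrt{2L\log L}$. For every such $f$ and every $\zeta\in\R^N$,
\[
\ip{\zeta}{\E_q[fu]}\le t\,\E_q|f|+\sqrt L\;\E_q\big(|\ip\zeta u|-t\big)_+ .
\]
If $\zeta$ is standard Gaussian, then for each $x$ the variable $\ip{\zeta}{u(x)}$ is a centered Gaussian of variance at most $L$. Thus $\E_\zeta(|\ip{\zeta}{u(x)}|-t)_+\le\sqrt L\,e^{-t^2/2L}=1/\sqrt L$, and so
\[
\E\sup_{a\in W}\ip\zeta a\le4\sqrt{2Ls\log L}+1 .
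\]
By Sudakov's inequality, $W$ can be covered by $\exp(O(1+Ls\log L))$ balls of radius $1/40$. Hence $JW$ can be covered by the same number of balls of radius $1/20$.

\emph{Conclusion.} Consider all sums of a center of the first cover and a center of the second. There are $\exp(O(1+Ls\log L))$ of them, and by \eqref{eq:decomp} every $z$ is within $3/20$ of one. Assign each $q'\in T$ to such a point. Each resulting class has spread at most $3\lambda/10\le\lambda/2$.
\end{proof}

\subsection{Proof of the Structural Lemma: All Scales}\label{sec:all}

Since $M\preceq(1+\gamma)I$ and $|\theta|\le R$, the set $\cQ$ has spread at most $4R$. Apply Lemma~\ref{lem:halve} to $\cQ$ with $\lambda=4R$, then to each resulting class with $\lambda=2R$, and so on for as long as $\lambda\ge\rho$. After $O(\log(R/\rho))$ rounds every class has spread at most $\rho$, and the number of classes is as stated in Lemma~\ref{lem:structural}.

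For $a,b>0$ we have $(\sqrt a-\sqrt b)^2\le\frac14(a-b)\log(a/b)$. So if $q$ and $q'$ lie in the same class and $v=\log(dq'/dq)$, then \eqref{eq:key} gives
\[
d_G(q,q')^2\le\tfrac14\,\E_q\big[\one_G\,v(e^v-1)\big]\le\tfrac12\sqrt s\,\rho\le\tfrac12\sqrt c\,\rho^2\le\rho^2/16 .
\]
This proves Lemma~\ref{lem:structural}, and with it Theorem~\ref{thm:main}. \qed

\section{Lower Bounds}\label{sec:lb}

Both lower bounds use the second moment method~\cite{IS03,Pan08}. Let $p$ be uniform on $X\times\{\pm1\}$ for a finite set $X$. For $h:X\to\{\pm1\}$ let $q_h(x,y)=p(x,y)(1+\eps yh(x))$, so that $\|q_h-p\|_1=\eps$. Let $h$ be random, let $h'$ be an independent copy, and let $\ip h{h'}$ be the average of $hh'$ over $X$. Expanding the square of the likelihood ratio gives
\begin{equation}\label{eq:chi}
1+\chi^2\big(\E_h\,q_h^{\otimes m}\,\big\|\,p^{\otimes m}\big)=\E\big(1+\eps^2\ip h{h'}\big)^m\le\E\exp\big(m\eps^2\ip h{h'}\big).
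\end{equation}
The total variation distance is at most $\frac12\sqrt{\chi^2}$, and a tester with $m$ samples exists only if this distance is at least $1/3$.

\begin{proof}[Proof of Proposition~\ref{prop:lb}]
Let $|X|=\lfloor N/2\rfloor$, and let $V$ consist of all functions on $X\times\{\pm1\}$. (If $N$ is odd, split one point into two and let $V$ contain all functions on the resulting set.) Each $q_h$ lies in $\cE(p,V,2)$. For uniformly random $h$, the right side of \eqref{eq:chi} is at most $\exp(m^2\eps^4/(2|X|))$. Hence $m=\Omega(\sqrt N/\eps^2)$.

For Ising models we may assume $n\ge4$. Let $r=2\lfloor n/4\rfloor$, and place the instance above on $[r]^2$, with $2\eps$ in place of $\eps$. Every distribution $\nu$ of this instance has $r^2\nu(a,b)\in[1/2,3/2]$. Associate with $\nu$ the distribution of $(\omega,\omega')\in\{0,1\}^r\times\{0,1\}^r$ whose log-density is, up to a constant,
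\[
\sum_{a,b}\log\big(r^2\nu(a,b)\big)\,\omega_a\omega'_b-\kappa\Big(\sum_a\omega_a-1\Big)^2-\kappa\Big(\sum_b\omega'_b-1\Big)^2 .
\]
This is an Ising model after an affine change of variables, and any remaining spins are left uniform. Conditioned on $\omega$ and $\omega'$ being standard basis vectors, it is a copy of $\nu$. The other configurations have total probability at most $2^ne^{r^2-\kappa}$. With $\kappa=\mathrm{poly}(n/\eps)$ we can make this at most $\eps^2/(1000n)$. The alternatives then stay $\eps$-far from the null, and the law of $m\le n/\eps^2$ samples changes by at most $1/1000$ in total variation. So $m=\Omega(r/\eps^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
Fix integers $a,D\ge1$ with $(1-\frac1{2D})\frac a{a+1}>1-\eta$, and let $A=2^a$. Implied constants in this proof may depend on $a$ and $D$. Let $d$ be the largest integer with $(2A)^{dD}\le N$, and put
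\[
B=\{0,\dots,A-1\}^d,\qquad I=\{0,\dots,2A-2\}^d,\qquad b=|B|=A^d .
\]
Then $|I|^D\le N$ and $b^D=\Omega(N^{a/(a+1)})$. For $i\in I$, let $\chi_i:\{0,1\}^{ad}\to\{\pm1\}$ be the parity function indexed by the binary digits of $i\bmod A$. The functions $\chi_i$ and $\chi_{i'}$ are orthogonal unless $i\equiv i'\pmod A$.

\emph{The random function.} The points of $X$ are the tuples $x=(t_1,r_1,\dots,t_D,r_D)$ with $t_j\in B$ and $r_j\in\{0,1\}^{ad}$. Consider the tree of words of length at most $D$ over the alphabet $I$. Give each internal node $w$ a uniform shift $\alpha_w\in B$ and each leaf $w$ a uniform sign $\sigma_w$, all independently. A point $x$ determines a leaf $i_1\cdots i_D$ through the rule $i_j=t_j+\alpha_{i_1\cdots i_{j-1}}$. We set
\[
h(x)=\sigma_{i_1\cdots i_D}\prod_{j=1}^D\chi_{i_j}(r_j).
\]

\emph{Every $h$ is a halfspace.} We make a single monomial dominate at each point, as in Viro's patchworking~\cite{Vir84}. Let $E=4dA^2$ and $T_j=(2N)^{(2E+1)^{D-j}}$. For each leaf $w=i_1\cdots i_D$ define
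\[
\phi_w(x)=\prod_j\chi_{i_j}(r_j)\,T_j^{2\ip{i_j}{t_j}},\qquad
\theta_w=\sigma_w\prod_jT_j^{2\ip{i_j}{\alpha_{i_1\cdots i_{j-1}}}-|i_j|^2}.
\]
The map $\phi$ does not depend on the shifts or the signs. We have $|\theta_w\phi_w(x)|=\prod_jT_j^{e_j}$, where
\[
e_j=|t_j+\alpha_{i_1\cdots i_{j-1}}|^2-|i_j-t_j-\alpha_{i_1\cdots i_{j-1}}|^2\in[-E,E].
\]
The term of the leaf determined by $x$ has sign $h(x)$ and absolute value at least $1$. Consider another leaf, and let $j$ be the first level at which it departs from this one. Its exponents agree before level $j$, its exponent $e_j$ is smaller by at least $1$, and each later exponent is larger by at most $2E$. Since $2E\sum_{k>j}(2E+1)^{D-k}=(2E+1)^{D-j}-1$, its term is smaller by a factor of at least $2N$.

There are at most $N$ leaves, so $\sign\ip\theta{\phi(x)}=h(x)$ and $|\ip\theta{\phi(x)}|\ge1/2$. As $E=O(\log N)$, all entries of $\phi$ and $\theta$ are at most $\exp(O(\log^{D+1}N))$ in absolute value. Rescaling and padding with zeros gives the stated bounds on $\phi$ and $\Theta$.

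\emph{The overlap is a critical branching process.} Let $h'$ be an independent copy of $h$, with shifts $\alpha'$ and signs $\sigma'$. Fix $t=(t_1,\dots,t_D)$. Suppose that the two paths determined by $t$ first differ at level $j$, just below the node $w$. Then $\alpha_w\ne\alpha'_w$, so $i_j\not\equiv i_j'\pmod A$, and $hh'$ averages to zero over $r_j$. If instead both paths end at the same leaf $w$, then $hh'=\sigma_w\sigma'_w$.

Different $t$ lead to different leaves. So, given the shifts, $b^D\ip h{h'}$ is a sum of $Z$ independent uniform signs, where $Z$ is the number of $t$ whose two paths agree. The right side of \eqref{eq:chi} is therefore at most $\E e^{\kappa Z}$, with $\kappa=m^2\eps^4/(2b^{2D})$.

The variable $Z$ is the size of generation $D$ in a branching process. In this process a node $w$ has $b$ children if $\alpha_w=\alpha'_w$, which has probability $1/b$, and no children otherwise. Let $Z_j$ be the size of generation $j$, and let $\psi_j=\E e^{\kappa Z_j}-1$. Then $\psi_0=e^\kappa-1$ and
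\[
\psi_{j+1}=\frac{(1+\psi_j)^b-1}b\le\psi_j(1+b\psi_j)\qquad\text{whenever } b\psi_j\le1 .
\]
If $\kappa\le1/(6bD)$, then $\psi_0\le1/(3bD)$, and by induction $\psi_j\le\psi_0(1+1/D)^j\le1/(bD)$ for all $j\le D$. Hence the $\chi^2$ divergence in \eqref{eq:chi} is at most $1/b=o(1)$ whenever $m\le b^{D-1/2}/(\sqrt{3D}\,\eps^2)$. For large $N$ this range includes every $m\le N^{1-\eta}/\eps^2$.
\end{proof}

For the application to logistic regression, take $\eps=1$ and replace $\sign\ip\theta{\phi(x)}$ by $\tanh\ip{\theta\log N}{\phi(x)}$. Given $x$, the label $y$ now follows a logistic model with parameters of quasi-polynomial size. Each $q_\theta$ moves by $O(N^{-2})$ in $L_1$ distance. So it remains $1/2$-far from $p$, and $N^{1-\eta}$ samples still give only a vanishing advantage.

\section{Conclusions and Future Work}

We have shown that identity testing takes polynomially fewer samples than the generic learning bound in every exponential family whose parameters have quasi-polynomial size. This includes Ising models far outside the high-temperature regime. The bound is nearly optimal for $\eps\le N^{-1/4}$.

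The result has three limitations. First, we have not determined the optimal exponent of $N$ for constant $\eps$. Second, the bound $R$ is used to limit the number of scales, and we make no claim without it. Third, the tester goes through an exponentially long list of sets. The hardness result of~\cite{BBCSV19} concerns a null hypothesis given by its parameters, so it is natural to ask whether our sample bound can be reached in polynomial time when one can also sample from $p$.

\appendix
\section*{Appendix: Omitted Proofs}

\section{Removing Outliers}

\begin{proof}[Proof of Lemma~\ref{lem:outlier}]
Let $G_0=X$. Given $G_k$, define
\[
M_k=\E_p[\one_{G_k}\phi\phi^\top]+\gamma I,\qquad G_{k+1}=\{x\in G_k:\ \phi(x)^\top M_k^{-1}\phi(x)\le L\}.
\]
For a positive definite matrix $Y$ we have $-\log\det Y\ge\tr(I-Y)$. Applying this to $Y=M_k^{-1/2}M_{k+1}M_k^{-1/2}$ gives
\[
\log\det M_k-\log\det M_{k+1}\ge\E_p\big[\one_{G_k\setminus G_{k+1}}\,\phi^\top M_k^{-1}\phi\big]\ge L\cdot p(G_k\setminus G_{k+1}).
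\]
Now $\det M_0=(1+\gamma)^N$, and $\det M_k\ge\gamma^N$ for all $k$. Summing over $k$ shows that $G=\bigcap_kG_k$ satisfies $p(X\setminus G)\le N\log(1+1/\gamma)/L=\delta$.

By dominated convergence, $M_k\to M$. Every $x\in G$ has $\phi(x)^\top M_k^{-1}\phi(x)\le L$ for all $k$, and so $|u(x)|^2\le L$. Outside $G$ we have $u=0$.
\end{proof}

\section{Testing the First Two Moments}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Let $\ell=\lceil C\sqrt N/s\rceil$ for a large universal constant $C$, and draw two independent batches of $\ell$ samples. For a bounded function $F$ with values in a Euclidean space, let $\bar F_1$ and $\bar F_2$ be its averages over the two batches, and define
\[
Z_F=\ip{\bar F_1-\E_pF}{\bar F_2-\E_pF}.
\]
Let $\Delta=\E_qF-\E_pF$, and let $\Sigma$ be the covariance of $F$ under $q$. Since the batches are independent, $\E Z_F=|\Delta|^2$ and $\Var Z_F=2\Delta^\top\Sigma\Delta/\ell+\|\Sigma\|_F^2/\ell^2$. Using $0\preceq\Sigma\preceq\E_q[FF^\top]$, we get
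\begin{equation}\label{eq:var}
\Var Z_F\le\frac2\ell\,\E_q\ip\Delta F^2+\frac1{\ell^2}\,\E\ip{F(x)}{F(x')}^2,
\end{equation}
where $x,x'$ are independent samples from $q$.

Let $Z_1$ be this statistic for $F=u$, and let $Z_2$ be the statistic for $F=uu^\top$ with the Frobenius inner product. Put $k=Ls\le N$. The test outputs ``NO'' if $Z_1\ge s/2$ or $Z_2\ge k/2$, and ``YES'' otherwise.

Write $a_1=\E Z_1=|\mu_q-\mu_p|^2$ and $a_2=\E Z_2=\|D\|_F^2$, where $D=S_q-S_p$. Since $0\preceq S_p\preceq I$, we have $\|S_q\|_{\rm op}\le1+\sqrt{a_2}$ and $\E\ip{u(x)}{u(x')}^2=\|S_q\|_F^2\le2(N+a_2)$. Since $|u|^2\le L$, we also have
\[
\E_q(u^\top Du)^2\le L\,\E_q|Du|^2=L\tr(DS_qD)\le L\|S_q\|_{\rm op}\,a_2,\qquad\E\ip{u(x)}{u(x')}^4\le L^2\|S_q\|_F^2 .
\]
Substitute these bounds into \eqref{eq:var}, and use $1/\ell\le s/(C\sqrt N)$ and $L/\ell\le k/(C\sqrt N)$. This gives
\[
\Var Z_1\le\frac{2s\,a_1(1+\sqrt{a_2})}{C\sqrt N}+\frac{2s^2(N+a_2)}{C^2N},\qquad
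\Var Z_2\le\frac{2k\,a_2(1+\sqrt{a_2})}{C\sqrt N}+\frac{2k^2(N+a_2)}{C^2N}.
\]
There are three cases.
\begin{itemize}
\item If $q=p$, then $a_1=a_2=0$, $\Var Z_1\le2s^2/C^2$ and $\Var Z_2\le2k^2/C^2$.
\item If $a_2>k$, then we use that $(1+\sqrt a)/a$ and $(N+a)/a^2$ decrease in $a$, together with $k\le N$. This gives $\Var Z_2\le(4/C+4/C^2)\,a_2^2$.
\item If $a_2\le k$ and $a_1>s$, then $a_2\le N$, and so $\Var Z_1\le(4/C+4/C^2)\,a_1^2$.
\end{itemize}
In each case, Chebyshev's inequality shows that the test errs with probability $O(1/C)$. This is at most $1/10$ for large $C$.
\end{proof}

\end{document}
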